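\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sM}{M^{1/2}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\esssup}{ess\,sup}
\def\a{\alpha}
\def\e{\varepsilon}
\def\z{\zeta}
\def\p{\partial}
\def\O{\Omega}
\allowdisplaybreaks

\begin{document}

\title[A uniform maximum principle]{A maximum principle for the stationary Boltzmann equation, uniform in the Knudsen number}
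\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linearized Boltzmann equation has no comparison principle, and the known sup-norm estimates for its boundary value problems in three dimensions deteriorate as the Knudsen number tends to zero. We prove that no deterioration occurs for stationary solutions. In every bounded Lipschitz domain, for incoming data and for diffuse reflection, the solution is bounded by the data in a weighted $L^\infty$ norm, with a constant independent of the Knudsen number. This solves the nonlinear problem for bounded measurable data that deviate from equilibrium by a small multiple of the Knudsen number. For $C^1$ domains, convex or not, and continuous data, we deduce that the Navier--Stokes--Fourier solution together with the flat Knudsen layer describes the gas uniformly up to the wall.
\end{abstract}

\maketitle
\tableofcontents

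\section{Introduction}

Let $\O\subset\R^3$ be a bounded domain with outward unit normal $n$, and put $\Gamma^\pm:=\{(x,\z)\in\p\O\times\R^3\mid \pm\z\cdot n(x)>0\}$. The distribution function $F(x,\z)$ of a steady gas with Knudsen number $0<\e\le1$ satisfies
\begin{equation}\label{BE}
\e\,\z\cdot\nabla_xF=Q(F,F)\quad\text{in }\O\times\R^3 .
\end{equation}
We consider the cutoff collision operator
\[
Q(F,G):=B_0\int_{\R^3}\int_{S^2}|\z-\z_*|^{\gamma-1}((\z_*-\z)\cdot\omega)_+\,[F(\z')G(\z_*')-F(\z)G(\z_*)]\,d\omega d\z_*,
\]
where $B_0>0$, $0\le\gamma\le1$, $\z'=\z+((\z_*-\z)\cdot\omega)\omega$ and $\z_*'=\z+\z_*-\z'$. Hard spheres correspond to $\gamma=1$. Two boundary conditions on $\Gamma^-$ are treated together, and an index $\iota$ distinguishes them:
\begin{equation}\label{BC}
F=F_0\quad(\iota=0),\qquad F=F_0\,\sqrt{2\pi}\int_{\z_*\cdot n>0}F(x,\z_*)\,\z_*\cdot n\,d\z_*\quad(\iota=1).
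\end{equation}
The first is the incoming condition. The second is diffuse reflection if $F_0$ is the wall Maxwellian, normalized so that no mass crosses the wall.

Let $M:=(2\pi)^{-3/2}e^{-|\z|^2/2}$, $F=M+\e\sM f$ and $F_0=M+\e\sM f_0$. Then \eqref{BE}--\eqref{BC} becomes
\begin{equation}\label{NL}
\begin{cases}
\e\,\z\cdot\nabla_xf=Lf+\e\,\Gamma(f,f)&\text{in }\O\times\R^3,\\
f=\iota j[f]\sM+(1+\iota\e j[f])f_0&\text{on }\Gamma^-,
\end{cases}
\end{equation}
where
\begin{gather*}
\Gamma(g,h):=M^{-1/2}Q(\sM g,\sM h),\qquad Lh:=\Gamma(\sM,h)+\Gamma(h,\sM),\\
j[f](x):=\sqrt{2\pi}\int_{\z\cdot n>0}f\sM\,\z\cdot n\,d\z .
\end{gather*}
The associated linear problem is
\begin{equation}\label{LIN}
\begin{cases}
\e\,\z\cdot\nabla_xf=Lf+\phi&\text{in }\O\times\R^3,\\
f=\iota j[f]\sM+f_0&\text{on }\Gamma^-.
\end{cases}
\end{equation}

For fixed $\e$ these problems are well understood. The theory goes back to Guiraud \cite{Gui} for convex domains, and Esposito, Guo, Kim and Marra \cite{EGKM1} treated diffuse reflection in general smooth domains. For incoming data, Chen, Hsia and Kawagoe \cite{CHK} used a Fredholm alternative to obtain existence, a weighted $L^\infty$ bound and $W^{1,p}$ regularity in convex domains of positive curvature and of any size. Their argument does not say how the constant depends on the size. Since dilating $\O$ by $\e^{-1}$ is the same as introducing the Knudsen number $\e$, this dependence is a basic question for the passage to fluid dynamics.

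For neutron transport the comparison principle answers it at once. The Boltzmann operator $L$ has no such principle. The usual substitute is the $L^2$--$L^\infty$ method of Guo \cite{Guo}, which bounds $f$ by its averages over balls of radius $\e$ and therefore loses a factor $\e^{-3/2}$. An $L^6$ estimate reduces the loss to $\e^{-1/2}$, and this led to the steady Navier--Stokes--Fourier limit for diffuse reflection in \cite{EGKM2}. Convergence in the sup norm has been obtained by compensating the loss with a high order expansion, which requires smooth data and a regular boundary layer. This was done in a slab \cite{ELM}, in a disk \cite{Wu}, and in smooth convex domains with diffuse reflection \cite{WO}. The last two works use the geometric correction of Wu and Guo \cite{WG}. In smooth non-convex domains the limit is known in $L^2$, see \cite{OW}. To our knowledge, no estimate without loss was known in more than one space dimension.

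To state our results, write $L=-\nu+K$, where $\nu(\z)$ is the collision frequency. The orthogonal projection of $L^2(\R^3)$ onto the null space $\cN$ of $L$ is
\begin{equation}\label{P}
Pf=\Big(p+u\cdot\z+\theta\,\frac{|\z|^2-5}2\Big)\sM .
\end{equation}
We call $p$, $u$ and $\theta$ the pressure, velocity and temperature of $f$.

\begin{definition}
Fix $0<\a<1/4$. The space $L^\infty_\a$ consists of the functions with
\[
\|h\|_\a:=\esssup e^{\a|\z|^2}|h|<\infty,
\]
the supremum being taken over the set on which $h$ is defined. Solutions are understood in $L^\infty_\a$, in the sense of distributions. If $\iota=1$, we assume
\begin{equation}\label{comp}
\int_{\z\cdot n<0}f_0\sM\,\z\cdot n\,d\z=0\quad\text{a.e. on }\p\O,
\end{equation}
and we call a solution \emph{normalized} if $\int_{\O\times\R^3}f\sM=0$. If $\iota=0$, every solution counts as normalized.
\end{definition}

Our main result is the following maximum principle.

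\begin{theorem}\label{T1}
Let $\O\subset\R^3$ be a bounded Lipschitz domain and $\iota\in\{0,1\}$. Let $0<\e\le1$, $f_0\in L^\infty_\a$, $\nu^{-1}\phi\in L^\infty_\a$ and $P\phi=0$. Then \eqref{LIN} has a unique normalized solution, and
\begin{equation}\label{MP}
\|f\|_\a\le C\big(\|f_0\|_\a+\e^{-1}\|\nu^{-1}\phi\|_\a\big),
\end{equation}
where $C$ depends only on $\O$, $\a$, $B_0$ and $\gamma$.
\end{theorem}

\begin{remark}
Both powers of $\e$ in \eqref{MP} are optimal. For the source term, take $f=\theta(x)(|\z|^2-5)\sM$ with $\theta\in C_c^\infty(\O)$ of mean zero. Then $f_0=0$, and $\phi=\e\z\cdot\nabla_xf$ is of order $\e$ and satisfies $P\phi=0$.
\end{remark}

The source in \eqref{NL} is of order $\e$, so the nonlinear theory becomes uniform as well.

\begin{theorem}\label{T2}
Let $\O$ be a bounded Lipschitz domain. There are $\delta_0,C>0$, independent of $\e\in(0,1]$, with the following properties. If $\|f_0\|_\a\le\delta_0$, then \eqref{NL} has a unique normalized solution with $\|f\|_\a\le C\delta_0$. Two such solutions satisfy $\|f-\tilde f\|_\a\le C\|f_0-\tilde f_0\|_\a$. If $F_0\ge0$, then $F\ge0$.
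\end{theorem}

The limit $\e\to0$ involves the Milne problem at a point $X\in\p\O$:
\begin{equation}\label{Milne}
\begin{cases}
-(\z\cdot n(X))\,\p_zm=Lm&\text{for }z>0,\\
m=\iota j[m]\sM+f_0(X,\cdot)&\text{for }z=0,\ \z\cdot n(X)<0.
\end{cases}
\end{equation}
For $x\in\O$, let $d_x:=\dist(x,\p\O)$ and let $X(x)$ be any nearest boundary point. The positive constants $\mu$ and $\kappa$ below are defined in \eqref{muk}.

\begin{theorem}\label{T3}
Let $\O$ be a bounded $C^1$ domain. Let $f_0\in L^\infty_\a$ be independent of $\e$ and the restriction of a continuous function on $\p\O\times\R^3$. Suppose that $f^\e$ are normalized solutions of \eqref{NL}, bounded in $L^\infty_\a$ along a sequence $\e\to0$. Then there are a subsequence, a constant $\bar p$, functions $u,\theta\in C(\overline\O)$ and solutions $m_X\in L^\infty_\a$ of \eqref{Milne} such that, with $f^0:=(\bar p+u\cdot\z+\theta\frac{|\z|^2-5}2)\sM$, the following assertions hold.
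\begin{enumerate}
\item In $\O$, for some distribution $\pi$,
\begin{equation}\label{NSF}
-\mu\Delta u+\nabla\cdot(u\otimes u)+\nabla\pi=0,\quad\nabla\cdot u=0,\quad-\kappa\Delta\theta+\tfrac52\nabla\cdot(u\theta)=0 .
\end{equation}
\item $m_X(z,\cdot)\to f^0(X,\cdot)$ in $L^2(\R^3)$ as $z\to\infty$, uniformly in $X\in\p\O$.
\item As $\e\to0$,
\begin{equation}\label{conv}
\esssup_{x\in\O}\Big\|f^\e(x,\cdot)-f^0(x,\cdot)-\Big[m_{X(x)}\Big(\frac{d_x}\e,\cdot\Big)-f^0(X(x),\cdot)\Big]\Big\|_{L^2(\R^3)}\to0 .
\end{equation}
\end{enumerate}
For the solutions of Theorem~\ref{T2}, with $\delta_0$ small enough, the limit is unique and the whole family converges.
\end{theorem}

\begin{remark}
Every term in \eqref{conv} is bounded in $L^\infty_\a$. Hence the classical expansion with a flat Knudsen layer (see \cite{Sone}) holds for every velocity moment, uniformly up to the wall. A supremum in $\z$ is not to be expected, because the flat layer fails at grazing velocities already for neutron transport \cite{WG}. Our proof gives no rate in \eqref{conv}.
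\end{remark}

\begin{remark}
For a diffusely reflecting wall at temperature $1+\e\theta_w$, the datum $f_0$ converges in $L^\infty_\a$ to $\theta_w\frac{|\z|^2-4}2\sM$. Thus Theorem~\ref{T2} covers small bounded measurable $\theta_w$. If $\theta_w$ is also continuous, the Lipschitz estimate in Theorem~\ref{T2} reduces the limit to Theorem~\ref{T3}. In this case $m_X$ is independent of $z$, and $(u,\theta)=(0,\theta_w)$ on $\p\O$.
\end{remark}

We describe the proof of Theorem~\ref{T1}. Measure lengths in mean free paths, and let $\cU$ be the largest quadratic mean of $(u,\theta)$ over balls of a large radius $r$. A local energy inequality shows that the quadratic means of $f-Pf$ over these balls are $O(\cU/r)$, and those of the boundary trace are $O(\cU/\sqrt r)$, up to the data. At the scale $r$, the velocity is therefore almost a Stokes flow that vanishes on the wall. A Liouville theorem shows that it is much smaller than $\cU$ within distance $O(r)$ of the wall. The maximum modulus theorem for the Stokes system carries this smallness into the interior, and $\cU$ is absorbed. No boundary layer is constructed in this argument, which is why rough domains and data are allowed.

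The idea of inheriting estimates from the limit system by compactness is due to Avellaneda and Lin \cite{AL} in elliptic homogenization. The Stokes estimates are due to Shen \cite{Shen} and to Brown and Shen \cite{BS}. The step from averages to pointwise values is the iteration of Vidav \cite{Vidav} and Guo \cite{Guo}.

Section~2 collects preliminaries. The estimate \eqref{MP} is proved in Sections~3 and~4, and existence in Section~5. Theorem~\ref{T3} is proved in Sections~6 and~7.

\section{Preliminaries}

Constants $C,c>0$ may change from line to line and never depend on $\e$. We write $\la h\ra:=\int h\,d\z$, $|h|_2:=\la h^2\ra^{1/2}$ and $h^\perp:=h-Ph$. Repeated indices are summed.

\subsection{The collision operator}
The following facts are classical; see \cite{Gla} and \cite[Sections~2 and~7]{CHK}. The frequency $\nu$ is comparable to $(1+|\z|)^\gamma$, and $\nu_0:=\inf\nu>0$. The operator $L$ is symmetric, and
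\begin{equation}\label{coer}
-\la hLh\ra\ge c\la\nu(h^\perp)^2\ra .
\end{equation}
The kernel $k$ of $K$ is symmetric and continuous off the diagonal. For $0\le a<1/4$, the function $k_a:=|k(\z,\z_*)|e^{a|\z|^2-a|\z_*|^2}$ satisfies
\begin{equation}\label{k}
k_a\le C\frac{e^{-c|\z-\z_*|^2}}{|\z-\z_*|},\qquad\int k_a\,d\z_*\le\frac C{1+|\z|}.
\end{equation}
The gain part $K^+$ of $K$ obeys the same bounds. We have $P\Gamma(h,h)=0$ and
\begin{equation}\label{Gam}
\|\nu^{-1}\Gamma(g,h)\|_\a\le C\|g\|_\a\|h\|_\a ,
\end{equation}
and \eqref{Gam} holds for the gain and loss parts separately.

Put $A_{ij}:=(\z_i\z_j-\frac13|\z|^2\delta_{ij})\sM$ and $B_i:=\z_i\frac{|\z|^2-5}2\sM$. Let $\hat A,\hat B\in\cN^\perp$ solve $-L\hat A=A$ and $-L\hat B=B$. By \eqref{k} and Schur's test, $|\z|K$ is bounded on $L^2$, so $|\z|\hat A$ and $|\z|\hat B$ belong to $L^2$. By isotropy there are $\mu,\kappa>0$ with
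\begin{equation}\label{muk}
\la\hat A_{ij}A_{kl}\ra=\mu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\quad\la\hat B_iB_k\ra=\kappa\delta_{ik},\quad\la\hat A_{ij}B_k\ra=\la\hat B_kA_{ij}\ra=0.
\end{equation}

We use velocity averaging \cite{GLPS} in the following form. Suppose that $f_n\rightharpoonup f$ weakly-$*$ in $L^\infty_\a$ over an open set of positions, and that $\nu^{-1}\z\cdot\nabla f_n$ is bounded in $L^\infty_\a$. Then
\begin{equation}\label{avg}
\sup_\z|K(f_n-f)(\cdot,\z)|\to0\quad\text{in }L^1_{\rm loc}.
\end{equation}
The supremum is allowed because $\z\mapsto k(\z,\cdot)$ is continuous in $L^1$ and $K(f_n-f)$ decays uniformly in $\z$.

\subsection{Geometric estimates}
We use the variable $y=x/\e$ in $D:=\e^{-1}\O$. Then \eqref{LIN} reads
\begin{equation}\label{micro}
\z\cdot\nabla_yf=Lf+\phi\ \text{ in }D\times\R^3,\qquad f=\iota j[f]\sM+f_0\ \text{ on }\Gamma^- .
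\end{equation}
In Section~6, $D$ will be a half-space or $\R^3$. Let $d(y):=\dist(y,\p D)$ and $D_s(y):=D\cap B_s(y)$. For a function $h$ on $D$, let $h_{y,s}$ be its mean over $D_s(y)$, and put
\[
[h]_{y,s}:=s^{-3/2}\|h\|_{L^2(D_s(y))}.
\]
Centers $y$ always lie in $\overline D$. A finite cover of $\p\O$ by Lipschitz charts gives the following facts, uniformly in $\e\le1$.
\begin{enumerate}
\item[(G1)] $|\p D\cap B_s(y)|\le Cs^2$, and $|D_s(y)|\ge cs^3$ for $s\le\diam D$. Moreover $\|\psi\|_{L^2(\p D)}\le C\|\psi\|_{H^1(\R^3)}$.
\item[(G2)] If $\nabla p=\nabla\cdot G$ in $D$, then $\|p-p_{y,s}\|_{L^2(D_s(y))}\le C\|G\|_{L^2(D_{Cs}(y))}$.
\item[(G3)] For a.e.\ $y\in\p D$ there is a cone of velocities, of fixed aperture, on which $\z\cdot n\ge c|\z|$ and $y-t\z\in D$ for $0<t|\z|<c$.
\item[(G4)] For $0<t\le t_0$ there are domains $\O_t$ of uniformly bounded Lipschitz character such that $\{x\in\O\mid d_x>C_1t\}\subset\O_t$ and $\overline{\O_t}\subset\{x\in\O\mid d_x>t\}$.
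\end{enumerate}
Property (G2) is Ne\v cas' inequality \cite[Chapter III]{Galdi}. It is applied on a ball, on a coordinate cylinder intersected with $D$, or on $D$ itself, chosen between $D_s(y)$ and $D_{Cs}(y)$. In (G4), $\O_t$ is the image of $\O=\O_0$ under the flow of a smooth inward transversal vector field.

\subsection{The Stokes system}
We call $H=(h,\vartheta)$ a \emph{Stokes pair} if $\vartheta$ is harmonic and $-\Delta h+\nabla\pi=0$, $\nabla\cdot h=0$ for some $\pi$. We use two theorems on a bounded Lipschitz domain $Z\subset\R^3$ with connected boundary. Their constants depend only on the Lipschitz character of $Z$, and in the second theorem on its size.
\begin{itemize}
\item (Shen \cite{Shen}) The $H^1$ solution of the Stokes system with Lipschitz boundary values of zero flux is continuous on $\overline Z$, and $\sup_Z|h|\le C\sup_{\p Z}|h|$.
\item (Brown and Shen \cite{BS}) There is $q>3$ such that the $H^1_0$ solution of $-\Delta h+\nabla\pi=G$, $\nabla\cdot h=g$ satisfies $\|h\|_{W^{1,q}}\le C(\|G\|_{W^{-1,q}}+\|g\|_{L^q})$.
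\end{itemize}

\begin{proposition}\label{stokes}
\begin{enumerate}
\item Let $E$ be the epigraph of a Lipschitz function with $0\in\p E$. Let $H\in H^1(E\cap B_s)$ be a Stokes pair that vanishes on $\p E\cap B_s$. Then
\[
|H(y)|\le C(|y|/s)^\sigma s^{-3/2}\|H\|_{L^2(E\cap B_s)}\quad\text{for }y\in E\cap B_{s/2},
\]
where $C,\sigma>0$ depend only on the Lipschitz constant.
\item A Stokes pair in a neighborhood of $\overline{\O_t}$ satisfies $\sup_{\O_t}|H|\le C\sup_{\p\O_t}|H|$, with $C$ independent of $t\in(0,t_0]$.
\item Continuous boundary values on $\p\O$ with $\int_{\p\O}h\cdot n\,dS=0$ are attained by a Stokes pair in $C(\overline\O)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The statements on $\vartheta$ are classical. For (1), take $s=1$. Caccioppoli's and Ne\v cas' inequalities bound $\nabla h$ and $\pi$ locally in $L^2$. A cutoff of $h$ then solves a Stokes system with $G\in L^2$ and $g\in L^6$. The $W^{1,q}$ estimate and Morrey's inequality give (1).

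If $\p\O$ is connected, (2) is Shen's theorem. In general, put $m:=\sup_{\p\O_t}|h|$ and let $Z$ be the part of $\O_t$ in a coordinate cylinder of fixed size. Cut off $h$ on the graph part of $\p Z$, correct the flux on the top of $Z$, and solve the Stokes system in $Z$ with these data. The solution $h'$ satisfies $|h'|\le Cm$, and it equals $h$ on the middle half of the graph. Applying (1) to $h-h'$, we obtain
\[
|h|\le Cm+C\dist(\cdot,\p\O_t)^\sigma\sup_{\O_t}|h| .
\]
If (2) failed, there would be $t_k\to t$ and solutions $h_k$ with $\sup|h_k|=1$ and $m_k\to0$. By Caccioppoli's inequality for $h_k-h_k'$, a subsequence converges locally uniformly to a solution in $H^1_0(\O_t)$, which is zero. The displayed inequality then gives $\sup|h_k|\to0$, a contradiction.

The same local comparison shows that the $H^1$ solution in $\O$ with smooth data is continuous on $\overline\O$. Letting $t\to0$ in (2) and approximating the data gives (3).
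\end{proof}

\subsection{From averages to pointwise bounds}
If $f$ and $\nu^{-1}\z\cdot\nabla f$ belong to $L^\infty_\a$, then $f$ has traces on $\Gamma^\pm$ bounded by $\|f\|_\a$, and Green's formula holds for $f$ and $f^2$. For $0\le\lambda\le1$ consider
\begin{equation}\label{lam}
\z\cdot\nabla f+\nu f=\lambda Kf+\phi,\qquad f=\lambda\iota j[f]\sM+f_0\ \text{ on }\Gamma^- .
\end{equation}
With $\tau(y,\z):=\inf\{t>0\mid y-t\z\notin D\}$, we have almost everywhere in $D\times\R^3$ and on $\Gamma^+$
\begin{equation}\label{duh}
f(y,\z)=e^{-\nu\tau}f(y-\tau\z,\z)+S(\lambda Kf+\phi),\qquad Sh:=\int_0^\tau e^{-\nu t}h(y-t\z,\z)\,dt .
\end{equation}

\begin{lemma}\label{point}
Let $f\in L^\infty_\a$ solve \eqref{lam}, with no orthogonality condition on $\phi$ or $f_0$. Then, uniformly in $\lambda$,
\[
\|f\|_\a\le C\big(\|f_0\|_\a+\|\nu^{-1}\phi\|_\a+\cL\big),\qquad\cL:=\sup_y\|f\|_{L^2(D_1(y)\times\R^3)}.
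\]
\end{lemma}

\begin{proof}
Let $\ell(\z)\ge0$ be bounded in $L^1\cap L^2$. We claim that for $0<\delta<1$
\begin{equation}\label{claim}
\int\ell(\z)e^{\a|\z|^2}|SKf(y,\z)|\,d\z\le C\delta\|f\|_\a+C_\delta\cL .
\end{equation}
By \eqref{k}, the region where $|\z|>1/\delta$ or $t\notin[\delta,1/\delta]$ contributes at most $C\delta\|f\|_\a$. Elsewhere we use $|Kf(y',\z)|\le C|f(y',\cdot)|_2$, the Cauchy--Schwarz inequality in $\z$, and the change of variables $y'=y-t\z$, whose Jacobian is at least $\delta^3$. This proves \eqref{claim}.

Put $I:=\|f_0\|_\a+\|\nu^{-1}\phi\|_\a+\delta\|f\|_\a+C_\delta\cL$. By (G3),
\[
\sqrt{2\pi}\int_{\z\cdot n>0}e^{-\nu\tau}M\,\z\cdot n\,d\z\le1-c .
\]
Inserting \eqref{duh} in the definition of $j$ and using \eqref{claim}, we get $\|j\|_\infty\le(1-c)\|j\|_\infty+CI$. So the incoming values of $f$ are bounded by $CI$ in $L^\infty_\a$. Next insert \eqref{duh} in $Kf$ and use \eqref{claim} with $\ell=k_\a(\z,\cdot)$. This gives $\|Kf\|_\a\le CI$, and then \eqref{duh} gives $\|f\|_\a\le CI$. Take $\delta$ small.
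\end{proof}

\section{Estimates for the dissipation and the macroscopic fields}

In Sections~3 and~4, $f\in L^\infty_\a$ solves \eqref{micro}, with $P\phi=0$ and with \eqref{comp} if $\iota=1$. Let $p$ and $U:=(u,\theta)$ be given by \eqref{P}, let $\bar p$ be the mean of $p$ over $D$, and put
\[
N:=\|f_0\|_\a+\e^{-1}\|\nu^{-1}\phi\|_\a .
\]
On the boundary let $g:=f-\iota j[f]\sM$, so that $g=f_0$ on $\Gamma^-$. Define
\[
b:=|f^\perp|_2\ \text{ in }D,\qquad\beta^2:=\la|\z\cdot n|\,g^2\ra\ \text{ on }\p D .
\]
The dissipation measure and its maximal density at scales above $r$ are
\[
\cD:=b^2\,dy+\beta^2\,dS,\qquad\cE_r:=\sup_{y}\,\sup_{s\ge r}\,s^{-2}\cD(B_s(y)).
\]
The local estimates \eqref{energy}, \eqref{necas} and \eqref{korn} below also hold, with the same proofs, if $D$ is a half-space or $\R^3$ and $\phi=0$.

\subsection{The local energy inequality}

\begin{lemma}\label{Lenergy}
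For $s\ge1$ and every constant $p_0$,
\begin{equation}\label{energy}
\cD(B_s(y))\le Cs^2(N^2+p_0^2)+\frac Cs\int_{D_{2s}(y)}\big|\la\z(f-p_0\sM)^2\ra\big| .
\end{equation}
Moreover,
\begin{equation}\label{crude}
\cD(\R^3)\le C\e^{-2}N^2,\qquad\cE_1\le C(N+\|f\|_\a)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ equal $1$ on $B_s(y)$ and vanish outside $B_{2s}(y)$, with $|\nabla\chi|\le C/s$. For $h:=f-p_0\sM$, Green's formula gives
\[
-\int_D\chi^2\la fLf\ra+\frac12\int_{\p D}\chi^2\la(\z\cdot n)h^2\ra\,dS=\int_D\chi^2\la\phi f^\perp\ra+\int_D\chi\nabla\chi\cdot\la\z h^2\ra .
\]
If $\iota=1$, then $\la(\z\cdot n)g\sM\ra=0$ by \eqref{comp}, and so $\la(\z\cdot n)h^2\ra=\la(\z\cdot n)g^2\ra$. For both values of $\iota$ it follows that
\[
\la(\z\cdot n)h^2\ra\ge\tfrac12\beta^2-C(\|f_0\|_\a^2+p_0^2).
\]
By \eqref{coer} and Young's inequality, the source contributes at most $C|D_{2s}(y)|\e^2N^2$. This is at most $Cs^2N^2$, because $|D_{2s}(y)|\le Cs^2\e^{-1}$. This proves \eqref{energy}. For \eqref{crude} take $p_0=0$, and for its first bound take $\chi=1$.
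\end{proof}

\subsection{The moment equations}
Define
\begin{gather*}
\Pi:=\la Af\ra,\quad q:=\la Bf\ra,\quad T_{ijk}:=\la\z_k\hat A_{ij}f^\perp\ra,\quad T'_{ik}:=\la\z_k\hat B_if^\perp\ra,\\
a:=\la\hat A\phi\ra,\qquad a':=\la\hat B\phi\ra .
\end{gather*}
The first four are bounded by $Cb$, and the last two by $C\e N$. The conservation laws read
\begin{equation}\label{cons}
\nabla\cdot u=0,\qquad\nabla p+\nabla\cdot\Pi=0,\qquad\nabla\cdot q=0\qquad\text{in }D.
\end{equation}
Extend $f$ and $\phi$, and with them all these fields, by zero outside $D$. Test the equation with $\sM$, $\hat A$ and $\hat B$, and use \eqref{muk}. In the sense of distributions on all of $\R^3$ we obtain
\begin{equation}\label{const}
\begin{aligned}
\nabla\cdot u&=-\la(\z\cdot n)\sM g\ra\,dS,\\
\mu\big(\p_iu_j+\p_ju_i-\tfrac23\delta_{ij}\nabla\cdot u\big)&=a_{ij}-\Pi_{ij}-\p_kT_{ijk}-\la(\z\cdot n)\hat A_{ij}g\ra\,dS,\\
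\kappa\,\p_i\theta&=a'_i-q_i-\p_kT'_{ik}-\la(\z\cdot n)\hat B_ig\ra\,dS .
\end{aligned}
\end{equation}
We could replace $f$ by $g$ in the boundary terms because $\sM$, $\hat A$ and $\hat B$ are orthogonal to $\z\sM$. The densities of these terms are bounded by $C\beta$. Combining \eqref{cons} and \eqref{const}, we find in $D$
\begin{equation}\label{SF}
-\mu\Delta u_i+\p_ip=\p_j\p_kT_{ijk}-\p_ja_{ij},\quad\nabla\cdot u=0,\quad-\kappa\Delta\theta=\p_j\p_kT'_{jk}-\p_ja'_j .
\end{equation}

\begin{lemma}\label{Lpress}
For $s\ge r\ge1$,
\begin{gather}
\|p-p_{y,s}\|_{L^2(D_s(y))}^2\le C\cD(B_{Cs}(y)),\label{necas}\\
|p_{y,s}-\bar p|+[p-p_{y,s}]_{y,s}\le C(\cE_r/s)^{1/2}.\label{chain}
\end{gather}
If $\iota=0$, then $|\bar p|\le CN$.
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{cons} and (G2). Together with (G1), it gives $|p_{y,s}-p_{y,2s}|\le C(\cE_r/s)^{1/2}$ for $s\le\diam D$. For larger $s$ we have $p_{y,s}=\bar p$. Summing over dyadic radii proves \eqref{chain}.

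For the last claim, test the momentum equation with $y-y_0$, where $y_0\in D$. Since $\Pi$ has zero trace,
\[
3\int_Dp=\int_{\p D}\la(\z\cdot n)(\z\cdot(y-y_0))\sM f\ra\,dS .
\]
If $\iota=0$, then $f=g$ on the boundary, and the right side is at most $C\e^{-2}\cD(\R^3)^{1/2}\le C\e^{-3}N$ in absolute value.
\end{proof}

The field $U$ need not be in $H^1$, but its gradient is controlled at scales above one. Since $U$ is extended by zero, the next lemma also encodes its boundary values.

\begin{lemma}\label{Lkorn}
Let $s\ge1$ and let $\chi$ be the cutoff of Lemma~\ref{Lenergy}. Then
\begin{equation}\label{korn}
\int_{\R^3}\frac{|\xi|^2}{1+|\xi|^2}|\widehat{\chi U}(\xi)|^2d\xi\le C\Big(\cD(B_{2s}(y))+s^3\e^2N^2+s^{-2}\|U\|^2_{L^2(D_{2s}(y))}\Big).
\end{equation}
Moreover,
\begin{equation}\label{poly}
\|f\|_\a\le C\e^{-2}(N+|\bar p|).
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{const} by $\chi$. By the trace inequality in (G1), the squared $H^{-1}(\R^3)$ norms of $\nabla(\chi\theta)$ and of the symmetric gradient of $\chi u$ are bounded by the right side of \eqref{korn}. Since $|\xi\otimes v+v\otimes\xi|\ge|\xi||v|$, Plancherel's theorem gives \eqref{korn}.

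Without a cutoff, the same argument and \eqref{crude} bound the integral for $\hat U$ by $C\e^{-2}N^2$. As $|\hat U|\le C\e^{-3/2}\|U\|_{L^2}$, the frequencies $|\xi|\le c\e$ carry at most half of $\|U\|_{L^2}^2$. Thus $\|U\|_{L^2}\le C\e^{-2}N$. With \eqref{crude} and \eqref{necas} we get $\|f\|_{L^2}\le C\e^{-2}(N+|\bar p|)$, and Lemma~\ref{point} gives \eqref{poly}.
\end{proof}

\subsection{Comparison with a Stokes pair}
Fix $\eta\in C_c^\infty(B_1)$ with integral $1$, and put $\eta_r:=r^{-3}\eta(\cdot/r)$. Let $\cG$ be the kernel for which $\cG*(a,a')$ solves the system \eqref{SF} in $\R^3$ with $T=T'=0$. It consists of first derivatives of the fundamental solutions of the Stokes and Laplace equations, and it is homogeneous of degree $-2$.

\begin{lemma}\label{Ldec}
Let $r\ge1$. In $\{y\in D\mid d(y)>r\}$ we have $\eta_r*U=H+W_1+W_2$, where $H$ is a Stokes pair, $W_2=\cG*\eta_r*(a,a')$, and
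\[
\|W_1\|_\infty\le C(\cE_r/r)^{1/2},\qquad\|W_2\|_\infty\le CN .
\]
\end{lemma}

\begin{proof}
Mollify \eqref{SF}, and let $W_1$ be the solution in $\R^3$ generated by the terms containing $T$ and $T'$. It is the convolution of $(T,T')$ with mollified second derivatives of the fundamental solutions, which are bounded by $C(r+|y|)^{-3}$. Hence
\[
|W_1(y)|\le C\sum_{k\ge0}[b]_{y,2^kr}\le C\sum_{k\ge0}\Big(\frac{\cE_r}{2^kr}\Big)^{1/2}.
\]
The bound on $W_2$ follows from $|(a,a')|\le C\e N$ and $\diam D\le C/\e$. The remainder solves the homogeneous equations where $d>r$.
\end{proof}

\section{The maximum principle}

Put $N':=N+|\bar p|$ and $\cU_r:=\sup_y[U]_{y,r}$. By covering, $[U]_{y,s}\le C\cU_r$ for all $s\ge r$. We first control everything by $\cU_r$, with a gain of $1/r$ in the dissipation.

\begin{lemma}\label{Lgain}
There is $r_*$, independent of $\e$, such that for $r\ge r_*$
\[
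\cE_r\le C\big(N'^2+r^{-1}\cU_r^2\big),\qquad\|f\|_\a\le Cr^{3/2}(N'+\cU_r).
\]
\end{lemma}

\begin{proof}
Let $s\ge r$, and apply \eqref{energy} with $p_0=p_{y,2s}$. By \eqref{chain}, $p_0^2\le C(\bar p^2+\cE_r/r)$. From \eqref{P} we compute
\[
\la\z(f-p_0\sM)^2\ra=2(p-p_0)u+2\Pi u+2\theta q+\la\z(f^\perp)^2\ra .
\]
Splitting the last term at $|\z|=r^{1/2}$, we obtain
\[
\big|\la\z(f-p_0\sM)^2\ra\big|\le C|U|\,(|p-p_0|+b)+r^{1/2}b^2+Ce^{-\a r}\|f\|_\a^2 .
\]
On $D_{2s}(y)$, the $L^2$ norm of $U$ is at most $Cs^{3/2}\cU_r$. By \eqref{necas}, the $L^2$ norms of $p-p_0$ and $b$ are at most $Cs\,\cE_r^{1/2}$. Divide \eqref{energy} by $s^2$ and take the supremum over $y$ and $s$:
\begin{equation}\label{abs}
\cE_r\le CN'^2+Cr^{-1/2}\cU_r\cE_r^{1/2}+Cr^{-1/2}\cE_r+Ce^{-\a r}\|f\|_\a^2 .
\end{equation}
On the other hand, Lemma~\ref{point} and \eqref{chain} give
\begin{equation}\label{abs2}
\|f\|_\a\le CN+C\sup_y\|f\|_{L^2(D_r(y)\times\R^3)}\le Cr^{3/2}\big(N'+\cU_r+(\cE_r/r)^{1/2}\big).
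\end{equation}
Insert \eqref{abs2} in \eqref{abs}. Since $\cE_r$ is finite by \eqref{crude}, the terms containing $\cE_r$ can be absorbed when $r$ is large. This proves the first estimate, and \eqref{abs2} then gives the second.
\end{proof}

\begin{proposition}\label{apriori}
Every solution satisfies $\|f\|_\a\le C(N+|\bar p|)$, with $C$ independent of $\e$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $\e_n$ and solutions $f_n$ in $D^n:=\e_n^{-1}\O$ with $\|f_n\|_\a=1$ and $N_n'\to0$. By \eqref{poly}, $\e_n\to0$. Choose $r_n\to\infty$ so slowly that $r_n\e_n\to0$ and $r_n^2N'_n\to0$. By Lemma~\ref{Lgain}, $\cU_{r_n}\ge cr_n^{-3/2}$ for large $n$. We divide $f_n$ by $\cU_{r_n}$ and keep the notation. Using Lemma~\ref{Lgain} again, we have
\begin{equation}\label{norm}
\cU_{r_n}=1,\qquad N_n'=o(r_n^{-1/2}),\qquad\cE_{r_n}\le C/r_n .
\end{equation}

{\sc Step 1.} Let $y_n\in\overline{D^n}$ be arbitrary, and put $V_n(z):=U_n(y_n+r_nz)$. We show that a subsequence converges in $L^2_{\rm loc}(\R^3)$ to a limit $V$ that is constant, and that $V=0$ if $d(y_n)/r_n$ is bounded.

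Fix $R\ge1$ and apply \eqref{korn} with $s=Rr_n$. By \eqref{norm}, its right side is at most $C_Rr_n$. After rescaling, with a cutoff $\chi$ equal to $1$ on $B_R$, this reads
\[
\int\frac{|\xi|^2}{1+|\xi|^2/r_n^2}\,|\widehat{\chi V_n}(\xi)|^2\,d\xi\le C_R .
\]
In particular, the frequencies $|\xi|>\Lambda$ carry at most $C_R(\Lambda^{-2}+r_n^{-2})$ of the squared $L^2$ norm. So a subsequence converges in $L^2_{\rm loc}$, and by Fatou's lemma its limit $V$ belongs to $H^1_{\rm loc}(\R^3)$. Since $\cU_{r_n}=1$,
\begin{equation}\label{growth}
\|V\|_{L^2(B_s(z))}\le Cs^{3/2}\quad\text{for all }z\in\R^3,\ s\ge1 .
\end{equation}

Recall that $r_n\e_n\to0$. Along a subsequence, the domains $(D^n-y_n)/r_n$ therefore converge locally to a set $E$. This set is a Lipschitz epigraph if $d(y_n)/r_n$ is bounded, and it is $\R^3$ if $d(y_n)/r_n\to\infty$. In the variable $z$, the right sides of \eqref{SF} involve $T$, $T'$, $r_na$ and $r_na'$. The first two have $L^2(B_R)$ norm at most $C_R(\cE_{r_n}/r_n)^{1/2}$, and the last two are $O(r_n\e_nN_n)$. All of them tend to zero, so $V$ is a Stokes pair in $E$.

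If $E=\R^3$, interior estimates and \eqref{growth} show that $V$ is constant. Otherwise $V$ vanishes outside $E$, and hence its trace on $\p E$ is zero. Proposition~\ref{stokes}\,(1) with $s\to\infty$ and \eqref{growth} then give $V=0$.

{\sc Step 2.} Since the points $y_n$ in Step~1 were arbitrary,
\[
\sup\big\{|\eta_{r_n}*U_n(y)|\ \big|\ y\in D^n,\ d(y)\le C_1r_n\big\}\to0 .
\]
Write $\eta_{r_n}*U_n=H_n+W_{1,n}+W_{2,n}$ as in Lemma~\ref{Ldec}. By \eqref{norm}, $W_{1,n}$ and $W_{2,n}$ tend to zero uniformly. Hence $H_n\to0$ uniformly on the boundary of the domain $\e_n^{-1}\O_{r_n\e_n}$ given by (G4). By Proposition~\ref{stokes}\,(2), $H_n\to0$ uniformly in that domain. The remaining points of $D^n$ satisfy $d\le C_1r_n$. We conclude that $\eta_{r_n}*U_n\to0$ uniformly in $D^n$.

{\sc Step 3.} Choose $y_n$ with $[U_n]_{y_n,r_n}\ge1/2$. The constant $V$ of Step~1 then satisfies $\|V\|_{L^2(B_1)}\ge1/2$. But $V=\lim\eta_{r_n}*U_n(y_n)=0$ by Step~2. This contradiction completes the proof.
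\end{proof}

We can now deduce \eqref{MP}. If $\iota=0$, then $|\bar p|\le CN$ by Lemma~\ref{Lpress}. If $\iota=1$, then $f-\bar p\sM$ is a solution with the same data, so $\|f-\bar p\sM\|_\a\le CN$. For a normalized solution this forces $|\bar p|\le CN$. Thus \eqref{MP} holds in both cases, and uniqueness follows from it.

\section{Linear and nonlinear existence theory}

\subsection{The proof of Theorem~\ref{T1}}
It remains to prove existence. In this subsection $\e$ is fixed, and constants may depend on it. Let $\|\cdot\|_\pm$ be the $L^2$ norms on $\Gamma^\pm$ for the measure $|\z\cdot n|\,dS\,d\z$. We have $\|j[f]\sM\|_-\le\|f\|_+$, and solutions of \eqref{lam} satisfy
\begin{equation}\label{lamen}
\int_D\la f(\nu-\lambda K)f\ra+\frac12\|f\|_+^2=\frac12\|\lambda\iota j[f]\sM+f_0\|_-^2+\int_D\la\phi f\ra .
\end{equation}
Since $\nu-\lambda K\ge(1-\lambda)\nu$, this bounds $f$ in $L^2$ by the data, uniformly for $\lambda$ in compact subsets of $[0,1)$. By Lemma~\ref{point}, the same is true in $L^\infty_\a$. For $\lambda=0$ the problem is solved by \eqref{duh}. A small change of $\lambda$ can be moved into the data, so the method of continuity gives a solution $f_\lambda$ for every $\lambda<1$.

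Now take the data of Theorem~\ref{T1}. We claim that $f_\lambda$ stays bounded as $\lambda\uparrow1$. Otherwise, along a sequence, $h_\lambda:=f_\lambda/\|f_\lambda\|_\a$ has data tending to zero, and it converges weakly-$*$ together with its traces. The limit $h$ solves the homogeneous problem. By uniqueness, $h=0$ if $\iota=0$, and $h$ is a multiple of $\sM$ if $\iota=1$. In the latter case, test \eqref{lam} with $\sM$ and use $P\phi=0$ and \eqref{comp}. After division by $1-\lambda$ we get
\[
\int_D\la\nu\sM h_\lambda\ra+\frac1{\sqrt{2\pi}}\int_{\p D}j[h_\lambda]\,dS=0,
\]
so again $h=0$. By \eqref{avg}, $Kh_\lambda\to0$ in $L^2$. Then \eqref{lamen} gives $h_\lambda\to0$ in $L^2$, and Lemma~\ref{point} gives $\|h_\lambda\|_\a\to0$, which is false.

The claim is proved, and a weak-$*$ limit of $f_\lambda$ solves \eqref{LIN}. If $\iota=1$, we normalize it by adding a multiple of $\sM$. \qed

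\subsection{The proof of Theorem~\ref{T2}}
Given $h$, let $\Phi(h)$ be the normalized solution of \eqref{LIN} with source $\e\Gamma(h,h)$ and boundary datum $(1+\iota\e j[h])f_0$. These data are admissible. By \eqref{MP} and \eqref{Gam},
\begin{align*}
\|\Phi(h)\|_\a&\le C\|f_0\|_\a(1+\|h\|_\a)+C\|h\|_\a^2,\\
\|\Phi(h)-\Phi(\tilde h)\|_\a&\le C\big(\|f_0\|_\a+\|h\|_\a+\|\tilde h\|_\a\big)\|h-\tilde h\|_\a .
\end{align*}
For small $\delta_0$, the iteration of $\Phi$ from $0$ converges in a ball of radius $C\delta_0$. The same estimates give uniqueness in this ball and the Lipschitz dependence on $f_0$.

Suppose that $F_0\ge0$. For small $\delta_0$, the incoming values of $F$ are nonnegative, and the collision frequency of $F$ is at least $\nu/2$. The function $h:=M^{-1/2}\max(-F,0)$ is bounded by $\e|f|$. It vanishes for $|\z|\le R$, where $R\to\infty$ as $\delta_0\to0$, uniformly in $\e$. The gain term satisfies
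\[
M^{-1/2}Q^+(F,F)\ge-K^+h-C\delta_0\,\nu\,e^{-\a|\z|^2}\|h\|_\a .
\]
Integrating along characteristics and using \eqref{k}, we get $\|h\|_\a\le C(R^{-1}+\delta_0)\|h\|_\a$. Hence $h=0$ if $\delta_0$ is small. \qed

\section{Bounded solutions in the half-space and in the whole space}

\begin{lemma}\label{liou}
Let $D$ be a half-space or $\R^3$. Let $f\in L^\infty_\a$ solve \eqref{micro} with $\phi=0$ and with $f_0$ independent of $y$. Then $f$ is invariant under every translation that preserves $D$. In particular, if $D=\R^3$, then $f$ is a constant element of $\cN$.
\end{lemma}

\begin{proof}
Let $\delta h:=h(\cdot+e,\cdot)-h$ for such a translation $e$, and fix a center $y$. Suppose that $h$ is a bounded solution with zero boundary datum, and that $\|h\|^2_{L^2(D_s\times\R^3)}=O(s^l)$ as $s\to\infty$. Use \eqref{energy} with $p_0=0$, and split the velocity integral at $|\z|=s^{1/2}$. The dissipation of $h$ then satisfies $\cD(B_s)=O(s^{l-1/2})$.

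This bounds $\delta h^\perp$ directly, and it bounds $\delta p$ by \eqref{necas}. It bounds $\delta U$ by \eqref{korn}, since $|e^{i\xi\cdot e}-1|^2\le C_e|\xi|^2/(1+|\xi|^2)$. Therefore
\[
\|\delta h\|^2_{L^2(D_s\times\R^3)}=O(s^{l-1/2}).
\]
Start from $h=\delta f$ and $l=3$. After seven steps the exponent is negative, so $\delta^8f=0$. Thus $k\mapsto f(y+ke,\z)$ is a bounded polynomial on $\mathbb Z$, and $\delta f=0$.
\end{proof}

The Milne problem is classical \cite{BCN,CGS,GP}. We include a short proof of the properties that we need.

\begin{lemma}\label{Lmilne}
Let $m\in L^\infty_\a$ solve \eqref{Milne}. There is $m^\infty\in\cN$, with fields $(p^\infty,u^\infty,\theta^\infty)$, for which the following assertions hold.
\begin{enumerate}
\item $\int_0^\infty|m-m^\infty|_2^2\,dz\le C\|m\|_\a^2$, and $|m(z)-m^\infty|_2\to0$ as $z\to\infty$, uniformly for $\|m\|_\a\le1$. The mass flux $u\cdot n$ is independent of $z$.
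\item If $f_0=0$, then $p^\infty u^\infty\cdot n\ge0$, and equality implies $m=\iota p^\infty\sM$. In particular, a bounded solution is determined by $f_0$ and $p^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $n=-e_3$ and $\|m\|_\a\le1$. The identity $\frac12\frac d{dz}\la\z_3m^2\ra=\la mLm\ra$ and \eqref{coer} give $\int b^2dz\le C$. By \eqref{cons}, the quantities $u_3$, $p+\Pi_{33}$, $\Pi_{13}$, $\Pi_{23}$ and $q_3$ are constant. The last three are square integrable, so they vanish. Then \eqref{const} shows that $\mu u_i+T_{i33}$ for $i=1,2$ and $\kappa\theta+T'_{33}$ are constant too. These constants define $m^\infty\in\cN$ with $|m-m^\infty|_2\le Cb$.

The energy identity for $m-m^\infty$ gives
\[
I(z):=\int_z^\infty b^2\le C\la\z_3(m-m^\infty)^2\ra(z)\le Cb(z).
\]
Hence $I^2\le-CI'$ and $I(z)\le C/z$. Since $|\z_3\p_zm|\le C\nu e^{-\a|\z|^2}$, the map $z\mapsto m(z)\in L^2$ has a modulus of continuity independent of $m$. This proves (1).

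If $f_0=0$, then $\la\z_3m^2\ra=-\beta^2$ at $z=0$, and $\la\z_3m^2\ra\to2p^\infty u_3^\infty$ as $z\to\infty$. Thus
\[
p^\infty u^\infty\cdot n=\tfrac12\beta^2-\int_0^\infty\la mLm\ra\,dz\ge0 .
\]
In the case of equality, $b=0$ and $\beta=0$. So $m=m^\infty=\iota j[m]\sM$, which proves (2).
\end{proof}

\section{The hydrodynamic limit}

We prove Theorem~\ref{T3}. In the variable $y$, the function $f^\e$ solves \eqref{micro} with source $\e\Gamma(f^\e,f^\e)$ and datum $(1+\iota\e j[f^\e])f_0$. So $N\le C$, and $\cE_1\le C$ by \eqref{crude}. We pass to a subsequence along which the mean pressures $\bar p^\e$ converge to some $\bar p$, and
\[
\big(\la\hat A\,\Gamma(f^\e,f^\e)\ra,\la\hat B\,\Gamma(f^\e,f^\e)\ra\big)\rightharpoonup a^0\quad\text{weakly-$*$ in }L^\infty(\O).
\]
Points of $\O$ and of $\p\O$ at which $f^\e$ is evaluated are taken outside fixed null sets, so that \eqref{duh} holds for a.e.\ $\z$.

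\subsection{Limits at the scale of the mean free path}

\begin{lemma}\label{blow}
Let $x_\e\in\overline\O$ satisfy $x_\e\to x_0$ and $d_{x_\e}/\e\to z_0\in[0,\infty]$. Put $h^\e(y,\z):=f^\e(x_\e+\e y,\z)$.
\begin{enumerate}
\item If $z_0<\infty$, then \eqref{Milne} at $X=x_0$ has a unique bounded solution $m_{x_0}$ with $p^\infty=\bar p$, and $h^\e\rightharpoonup m_{x_0}(z_0-y\cdot n(x_0),\z)$ weakly-$*$.
\item If $z_0=\infty$, every weak-$*$ limit point of $h^\e$ is a constant element of $\cN$ with pressure $\bar p$.
\end{enumerate}
In both cases, along a weakly convergent subsequence, $f^\e(x_\e,\cdot)$ converges in $L^2(\R^3)$ to the value of the limit at $y=0$.
\end{lemma}

\begin{proof}
The rescaled domains converge to $\R^3$, or in $C^1_{\rm loc}$ to a half-space. By Green's formula, the traces of $h^\e$ converge weakly to those of a limit point $h$. Thus $h$ is a bounded solution of the linear problem with $\phi=0$ and datum $f_0(x_0,\cdot)$. By \eqref{chain}, its mean pressure over $D_s$ is $\bar p+O(s^{-1/2})$. Lemmas~\ref{liou} and \ref{Lmilne} now give (1) and (2).

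For the last claim we pass to the limit in \eqref{duh} at $y=0$. In case (1), extend $h$ beyond the wall by its boundary value, so that $Kh$ is continuous. The function $\omega_\e:=\sup_\z|K(h^\e-h)|$, extended by zero outside the rescaled domain, is bounded. It tends to zero in $L^1_{\rm loc}$ by \eqref{avg}. Hence, for every $R$,
\[
\int_{|\z|\le R}\int_0^\infty e^{-\nu_0t}\omega_\e(-t\z)\,dt\,d\z\le C_R\int\omega_\e(y)\frac{e^{-\nu_0|y|/R}}{|y|^2}\,dy\to0 .
\]
The exit times converge to those of the limit domain for a.e.\ $\z$, and the source tends to zero. So the second term of \eqref{duh} converges in measure.

The first term tends to zero when the limiting exit time is infinite. This covers case (2), as well as outgoing velocities at boundary points. Applying this to arbitrary sequences of boundary points, we see that $j[h^\e]\to j[h]$ locally uniformly. Since $f_0$ is continuous, the first term of \eqref{duh} then converges for the remaining velocities too. The uniform bound in $L^\infty_\a$ turns convergence in measure into convergence in $L^2$.
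\end{proof}

The map $(X,z)\mapsto m_X(z)\in L^2$ is continuous. Indeed, let $(X_k,z_k)\to(X,z)$. By the lemma we can choose $\e_k\to0$ and $x_k\to X$ with $d_{x_k}/\e_k\to z$ and $|f^{\e_k}(x_k)-m_{X_k}(z_k)|_2\le1/k$. By the lemma again, $f^{\e_k}(x_k)\to m_X(z)$.

It follows from Lemma~\ref{Lmilne}\,(1) that the fields $U_X=(u_X,\theta_X)$ of $m_X^\infty$ are continuous in $X$. The total mass flux of $f^\e$ through $\p\O$ vanishes. Applying Lemma~\ref{blow} at boundary points and using dominated convergence, we obtain
\begin{equation}\label{flux}
\int_{\p\O}u_X\cdot n\,dS=0 .
\end{equation}

\subsection{The proof of Theorem~\ref{T3}}
We now work in the variable $x$.

{\sc Step 1.} Put $W^0:=\cG*(a^0\mathbf 1_\O)$. It is continuous on $\R^3$, and its velocity part is divergence free. By \eqref{flux} and Proposition~\ref{stokes}\,(3), there is a Stokes pair $H^0\in C(\overline\O)$ with boundary values $U_X-W^0(X)$. Define
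\[
U^0=(u,\theta):=H^0+W^0 .
\]
Then $f^0(X,\cdot)=m_X^\infty$ on $\p\O$, and assertion (2) follows from Lemma~\ref{Lmilne}.

Fix $r\ge1$ and write $\eta_{r\e}*U^\e=H^\e+W_1^\e+W_2^\e$ as in Lemma~\ref{Ldec}. We have $|W_1^\e|\le Cr^{-1/2}$. Since the kernel $\cG$ is locally integrable, $W_2^\e\to W^0$ uniformly on $\overline\O$.

On $\p\O_{r\e}$ we have $r<d_x/\e\le C_1r$. There, Lemma~\ref{blow}\,(1) and Lemma~\ref{Lmilne}\,(1) give
\[
\limsup_{\e\to0}\sup_{\p\O_{r\e}}|\eta_{r\e}*U^\e-U^0|\le\sup_X\frac Cr\int_0^{(C_1+1)r}|m_X-m_X^\infty|_2\,dz\le Cr^{-1/2}.
\]
Applying Proposition~\ref{stokes}\,(2) to $H^\e-H^0$, we conclude that
\begin{equation}\label{inner}
\limsup_{\e\to0}\sup_{\O_{r\e}}|\eta_{r\e}*U^\e-U^0|\le Cr^{-1/2}.
\end{equation}

{\sc Step 2.} To prove \eqref{conv}, it suffices to consider sequences $x_\e$ as in Lemma~\ref{blow}. If $z_0<\infty$, then $f^\e(x_\e)$ and $m_{X(x_\e)}(d_{x_\e}/\e)$ both tend to $m_{x_0}(z_0)$. The two terms containing $f^0$ cancel in the limit.

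If $z_0=\infty$, then $x_\e\in\O_{r\e}$ for every fixed $r$ and small $\e$. By \eqref{inner}, the velocity and temperature of the constant in Lemma~\ref{blow}\,(2) are within $Cr^{-1/2}$ of $U^0(x_0)$, for every $r$. Hence $f^\e(x_\e)\to f^0(x_0)$. The bracket in \eqref{conv} tends to zero by assertion (2). This proves assertion (3).

{\sc Step 3.} In particular, $f^\e\to f^0$ in $L^2(\R^3)$ for a.e.\ $x$, and so $a^0$ is obtained from $\Gamma(f^0,f^0)$. For $h\in\cN$ one has $\Gamma(h,h)=-\frac12L(M^{-1/2}h^2)$, see \cite{BGL}. Therefore
\[
a^0=\tfrac12\big(\la AM^{-1/2}(f^0)^2\ra,\la BM^{-1/2}(f^0)^2\ra\big)=\big(u\otimes u-\tfrac13|u|^2Id,\ \tfrac52u\theta\big).
\]
By the definition of $U^0$, this is \eqref{NSF}.

{\sc Step 4.} Finally, consider two subsequential limits of the solutions of Theorem~\ref{T2}, the second one marked by a tilde. We first show that $U_X=\tilde U_X$. Let $\iota=0$. If $\bar p\ne\tilde{\bar p}$, then Lemma~\ref{Lmilne}\,(2) gives $(\bar p-\tilde{\bar p})(u_X-\tilde u_X)\cdot n>0$ for every $X$, which contradicts \eqref{flux}. So $\bar p=\tilde{\bar p}$ and $m_X=\tilde m_X$. If $\iota=1$, the same lemma gives $m_X-\tilde m_X=(\bar p-\tilde{\bar p})\sM$. In both cases $U_X=\tilde U_X$.

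Both $U^0$ and $\tilde U^0$ are bounded by $C\delta_0$. Using Proposition~\ref{stokes}\,(2) with $t\to0$ for $H^0-\tilde H^0$, and then Step~3, we find
\[
\|U^0-\tilde U^0\|_\infty\le C\|W^0-\tilde W^0\|_\infty\le C\delta_0\|U^0-\tilde U^0\|_\infty .
\]
So $U^0=\tilde U^0$ if $\delta_0$ is small. For $\iota=1$, the normalization shows that $\bar p$ is the mean of $\theta$, and hence it is determined as well. The limit is therefore unique, and the whole family converges. \qed

\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math., 40 (1987), pp.~803--847.

\bibitem{BCN} C.~Bardos, R.~E.~Caflisch and B.~Nicolaenko, \emph{The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas}, Comm. Pure Appl. Math., 39 (1986), pp.~323--352.

\bibitem{BGL} C.~Bardos, F.~Golse and C.~D.~Levermore, \emph{Fluid dynamic limits of kinetic equations I. Formal derivations}, J. Stat. Phys., 63 (1991), pp.~323--344.

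\bibitem{BS} R.~M.~Brown and Z.~Shen, \emph{Estimates for the Stokes operator in Lipschitz domains}, Indiana Univ. Math. J., 44 (1995), pp.~1183--1206.

\bibitem{CHK} I-K.~Chen, C.-H.~Hsia and D.~Kawagoe, \emph{On the existence and regularity of weakly nonlinear stationary Boltzmann equations: a Fredholm alternative approach}, arXiv preprint, January 2025.

\bibitem{CGS} F.~Coron, F.~Golse and C.~Sulem, \emph{A classification of well-posed kinetic layer problems}, Comm. Pure Appl. Math., 41 (1988), pp.~409--435.

\bibitem{EGKM1} R.~Esposito, Y.~Guo, C.~Kim and R.~Marra, \emph{Non-isothermal boundary in the Boltzmann theory and Fourier law}, Comm. Math. Phys., 323 (2013), pp.~177--239.

\bibitem{EGKM2} R.~Esposito, Y.~Guo, C.~Kim and R.~Marra, \emph{Stationary solutions to the Boltzmann equation in the hydrodynamic limit}, Ann. PDE, 4 (2018), Paper No.~1.

\bibitem{ELM} R.~Esposito, J.~L.~Lebowitz and R.~Marra, \emph{Hydrodynamic limit of the stationary Boltzmann equation in a slab}, Comm. Math. Phys., 160 (1994), pp.~49--80.

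\bibitem{Galdi} G.~P.~Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{Gla} R.~T.~Glassey, \emph{The Cauchy Problem in Kinetic Theory}, SIAM, 1996.

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal., 76 (1988), pp.~110--125.

\bibitem{GP} F.~Golse and F.~Poupaud, \emph{Stationary solutions of the linearized Boltzmann equation in a half-space}, Math. Methods Appl. Sci., 11 (1989), pp.~483--502.

\bibitem{Gui} J.-P.~Guiraud, \emph{Probl\`eme aux limites int\'erieur pour l'\'equation de Boltzmann lin\'eaire}, J. M\'ecanique, 9 (1970), pp.~443--490.

\bibitem{Guo} Y.~Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal., 197 (2010), pp.~713--809.

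\bibitem{OW} Z.~Ouyang and L.~Wu, \emph{Diffusive limit of the Boltzmann equation in bounded domains}, arXiv preprint, 2023.

\bibitem{Shen} Z.~Shen, \emph{A note on the Dirichlet problem for the Stokes system in Lipschitz domains}, Proc. Amer. Math. Soc., 123 (1995), pp.~801--811.

\bibitem{Sone} Y.~Sone, \emph{Molecular Gas Dynamics: Theory, Techniques, and Applications}, Birkh\"auser, 2007.

\bibitem{Vidav} I.~Vidav, \emph{Spectra of perturbed semigroups with applications to transport theory}, J. Math. Anal. Appl., 30 (1970), pp.~264--279.

\bibitem{Wu} L.~Wu, \emph{Hydrodynamic limit with geometric correction of stationary Boltzmann equation}, J. Differential Equations, 260 (2016), pp.~7152--7249.

\bibitem{WG} L.~Wu and Y.~Guo, \emph{Geometric correction for diffusive expansion of steady neutron transport equation}, Comm. Math. Phys., 336 (2015), pp.~1473--1553.

\bibitem{WO} L.~Wu and Z.~Ouyang, \emph{Asymptotic analysis of Boltzmann equation in bounded domains}, arXiv preprint, 2020.

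\end{thebibliography}

\end{document}
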